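# Densities of states and determinantal random point fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines all the scaling limits of unitary ensembles. A sequence of unitary ensembles, with arbitrary weights, converges in distribution if and only if its one-point measures converge vaguely. The limit depends only on the limiting one-point measure $\rho$, and every Radon measure occurs. Apart from fixed points, the limit is determinantal, with a kernel of Tracy–Widom form that arises from a symmetric Hamiltonian system. Conversely, every locally trace class projection of this form gives such a limit, so its point field is determined by its diagonal. In particular, sine, Airy and Bessel universality are each equivalent to convergence of the mean density. The proof shows that an average of a ratio of characteristic polynomials is a harmonic map into a negatively curved disc, with boundary values given by the integrated density of states.

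## 1. Introduction

Much of random matrix theory proceeds by choosing a weight, forming the joint distribution of $N$ eigenvalues, and rescaling about a point as $N\to\infty$. For unitarily invariant ensembles, the familiar limits are determinantal and have kernels
$$K(x,y)=\frac{f(x)g(y)-f(y)g(x)}{x-y}.\tag{1.1}$$
The sine, Airy and Bessel kernels are the standard examples, and new ones continue to appear [13]. Tracy and Widom [23] studied the case in which $f$ and $g$ satisfy differential equations with rational coefficients. Blower [4] placed these kernels in the setting of symmetric Hamiltonian systems
$$J\frac{d\Psi_\lambda}{dt}=\bigl(\lambda E(t)+F(t)\bigr)\Psi_\lambda,\qquad J=\begin{bmatrix}0&-1\\1&0\end{bmatrix},\tag{1.2}$$
and gave sufficient conditions for them to factor through Hankel operators and to define determinantal random point fields.

Two questions lie behind this work. Which point fields occur as limits of unitary ensembles? What must one know about a sequence of ensembles in order to identify its limit? We show that the one-point function answers both.

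**Definition** *(Random point field).* A random point field is the law of a random locally finite sum $X=\sum_j\delta_{x_j}$ on $\mathbf R$, where multiple points are allowed. We write $X(\varphi)=\sum_j\varphi(x_j)$. The *intensity*, or density of states, is the measure $\rho=\mathbf EX$. Convergence in distribution refers to the vague topology. The field is *determinantal*, with kernel $K$ relative to a measure $\mu$, if its correlation measures are $\det[K(x_j,x_k)]_{j,k=1}^l\,d\mu^{\otimes l}$.

We use the following facts from [22] without proof.

**Lemma 1.1.** *A locally trace class operator $0\le K\le I$ on $L^2(\mu)$ is the kernel of a unique determinantal random point field. If such operators converge in trace norm on every bounded interval, then the fields converge in distribution.*

**Definition** *(Unitary ensemble).* Let $N\ge1$, and let $\mu$ be a positive measure on $\mathbf R$ with at least $N$ points in its support and with finite moments up to order $2N-2$. The unitary ensemble $(\mu,N)$ is the field of $N$ points with joint law proportional to
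$$\prod_{j<k}(x_j-x_k)^2\,\mu(dx_1)\cdots\mu(dx_N).\tag{1.3}$$
It is determinantal, and its kernel is the projection in $L^2(\mu)$ onto the polynomials of degree less than $N$.

The weight may be discrete or singular, and it may vary arbitrarily along a sequence. Affine images of unitary ensembles are unitary ensembles, so rescaling is included in what follows. The main theorem is this.

**Theorem 1.2.** *For each positive Radon measure $\rho$ on $\mathbf R$ there is a random point field $\mathbf P_\rho$, with intensity $\rho$, such that the following hold.*

*(i) Every sequence of unitary ensembles whose intensities converge vaguely to $\rho$ converges in distribution to $\mathbf P_\rho$.*

*(ii) The map $\rho\mapsto\mathbf P_\rho$ is a homeomorphism from the positive Radon measures onto the closure of the set of unitary ensembles.*

*(iii) Suppose that $\rho(\{p\})<1$ for all $p$. Then $\mathbf P_\rho$ is determinantal, with a kernel (1.1) relative to $\mu(dx)=\rho(dx)/K(x,x)$, where $f$ and $g$ are real entire functions and $K(x,x)>0$. This kernel satisfies $0\le K\le I$ and $\operatorname{rank}(K-K^2)\le1$, and it arises from a system (1.2) with $F=0$ and $E\ge0$. For general $\rho$, one obtains $\mathbf P_\rho$ from a field of this kind by adding $\lfloor\rho(\{p\})\rfloor$ fixed points at each $p$.*

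*(iv) Conversely, let $K$ be a locally trace class orthogonal projection on $L^2(\mathbf R,\mu)$ whose kernel has the form (1.1) off the diagonal, with $f$ and $g$ real and measurable. Then its determinantal field is $\mathbf P_\rho$, where $\rho$ is the intensity of that field.*

Thus the universality classes of unitary ensembles are labelled by the Radon measures. For instance, a sequence converges to the sine field if and only if the expected number of points in each bounded interval converges to its length.

The theorem rests on an inequality between finite ensembles. Let $\omega_z$ be harmonic measure on $\mathbf R$ for the point $z$ of the upper half-plane $\mathbf C_+$. Given a unitary ensemble, let
$$H(s)=\rho((-\infty,s]),\qquad h(z)=\sum_{j=1}^N\omega_z((x_j,\infty)),\qquad Z(z)=\mathbf E\exp\bigl(-2\pi i(h(z)-\mathbf Eh(z))\bigr).\tag{1.4}$$
So $h$ is the harmonic extension of the counting function, and $Z$ measures its fluctuations. Let $b(t)=\sqrt{\{t\}(1-\{t\})}$, where $\{t\}$ is the fractional part of $t$.

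**Theorem 1.3.** *For any two unitary ensembles, not necessarily with the same number of points, and for all $c\in\mathbf R$ and $z\in\mathbf C_+$,*
$$\bigl|Z_1(z)-e^{2\pi ic}Z_2(z)\bigr|\le2\pi\int_{\mathbf R}b\bigl(H_1(s)-H_2(s)-c\bigr)\,\omega_z(ds).\tag{1.5}$$

The closest earlier result known to me is due to Lubinsky [18]. Under local regularity assumptions on the weight, he showed that bulk universality is equivalent to an asymptotic relation for the diagonal of the Christoffel–Darboux kernel; see also [2, 17]. He also identified subsequential limits as kernels of de Branges spaces, again under hypotheses on the weights [19]. For a fixed measure, Eichinger, Lukić and Simanek [14] and Eichinger, Lukić and Woracek [15] used canonical systems to obtain criteria for universality in terms of the local behaviour of that measure. For general $\beta$, particular limit fields have been characterized by loop equations [6] and by DLR equations [1]. Theorem 1.2 concerns $\beta=2$ only, but it makes no assumption on the weights and covers every limit.

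For fixed $N$, the intensity determines the ensemble by the convexity argument of density functional theory [11, 16]. That argument uses the intensity on the whole line. After rescaling, almost all of the $N$ points lie outside any bounded window, and nothing is assumed about them. Inequality (1.5) bounds their influence.

Section 2 collects the facts about finite ensembles that we need. In section 3 we show that $Z$ is a harmonic map and prove Theorem 1.3. Section 4 proves parts (i) and (ii) of Theorem 1.2, and section 5 proves part (iii). In section 6 we prove part (iv) and give applications.

## 2. Unitary ensembles and their determinants

**Definition** *(Elementary ensemble).* The ensemble $(\mu,N)$ is elementary if the support of $\mu$ is finite and has more than $N$ points.

**Lemma 2.1.** *(i) The law (1.3) of any unitary ensemble is a weak limit on $\mathbf R^N$ of the laws of elementary ensembles.*

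*(ii) Every positive Radon measure is a vague limit of intensities of elementary ensembles.*

**Proof.** (i) Approximate the finite measure $(1+x^2)^{N-1}\mu$ weakly by measures with finite supports of more than $N$ points. The function $\prod_{j<k}(x_j-x_k)^2/\prod_j(1+x_j^2)^{N-1}$ is bounded and continuous, so the laws converge.

(ii) By discretizing and then adding mass far away, we can approximate the given measure by measures $\sum_{x\in S}r_x\delta_x$, where $S$ is finite, $0<r_x<1$, and $N=\sum r_x$ is a positive integer. We show that each of these is an intensity.

Let $\Delta(T)$ be the Vandermonde determinant of $T\subset S$. For $t\in\mathbf R^S$ consider
$$\log\sum_{|T|=N}\Delta(T)^2\exp\Bigl(\sum_{x\in T}t_x\Bigr)-\sum_{x\in S}r_xt_x.\tag{2.1}$$
This is unchanged when a constant is added to $t$. Let $T$ index the $N$ largest entries of $t$, and let $t^*$ be the least of these. Then (2.1) is at least
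$$\sum_{x\in T}(1-r_x)(t_x-t^*)+\sum_{x\notin T}r_x(t^*-t_x)-C,$$
with $C$ independent of $t$. Hence (2.1) attains its minimum. The vanishing of its gradient says that $(\sum e^{t_x}\delta_x,N)$ has the required intensity. $\square$

Let $\chi(x)=1/(x-i)$, which maps $\mathbf R\cup\{\infty\}$ diffeomorphically onto a circle, and let
$$\|\varphi\|_L=\sup_{x\ne y}\frac{|\varphi(x)-\varphi(y)|}{|\chi(x)-\chi(y)|}.$$
Variance bounds of the following kind are due to Breuer and Duits [8].

**Lemma 2.2.** *Every unitary ensemble satisfies $\operatorname{Var}X(\varphi)\le\|\varphi\|_L^2$.*

**Proof.** Since $K$ is a projection,
$$\operatorname{Var}X(\varphi)=\frac12\iint|\varphi(x)-\varphi(y)|^2K(x,y)^2\,d\mu\,d\mu\le\frac12\|\varphi\|_L^2\,\|\chi K-K\chi\|_{HS}^2.$$
The operator $(I-K)\chi K$ annihilates the polynomials of degree less than $N$ that vanish at $i$. So it has rank at most one, and its norm is at most one. The same holds for its transpose $K\chi(I-K)$. Hence $\|\chi K-K\chi\|_{HS}^2\le2$. $\square$

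For $v,u\in\mathbf C^2$ write $[v,u]=\langle Jv,u\rangle=v_1u_2-v_2u_1$, where the pairing is bilinear. For an elementary ensemble with orthonormal polynomials $p_l$, the Christoffel–Darboux formula gives
$$K(x,y)=\sum_{l<N}p_l(x)p_l(y)=\frac{[\Psi(x),\Psi(y)]}{x-y},$$
where $\Psi$ is a vector of real polynomials. Throughout, $\eta=\operatorname{Im}z$. Since $[\Psi(z),\Psi(\bar z)]=2i\eta K(z,\bar z)$, the function $m=\Psi_1/\Psi_2$ maps $\mathbf C_+$ into itself. Multiplying $\Psi$ by a matrix in $SL_2(\mathbf R)$, we arrange that $m(i)=i$. Let
$$D(z)=\prod_{j=1}^N(z-x_j),\qquad M(z,w)=\mathbf E\,\frac{D(w)}{D(z)},\qquad \Phi(z)=\int\frac{\Psi(x)}{z-x}\,\mu(dx)\qquad(z\notin\mathbf R).$$
The next result is known [3, 5]; we include the short proof.

**Proposition 2.3.** *For an elementary ensemble, $M(z,w)=[\Psi(w),\Phi(z)]$. For distinct non-real $z_1,\dots,z_k,w_1,\dots,w_k$,*
$$\det\Bigl[\frac1{z_r-w_s}\Bigr]\;\mathbf E\prod_{r=1}^k\frac{D(w_r)}{D(z_r)}=\det\Bigl[\frac{M(z_r,w_s)}{z_r-w_s}\Bigr].\tag{2.2}$$

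**Proof.** Let $L_z$ be the polynomial of degree less than $N$ that interpolates $1/(z-x)$ at $x_1,\dots,x_N$. Then
$$\frac{D(w)}{D(z)(z-w)}=\frac1{z-w}-L_z(w).$$
Form the square matrix $A$ by evaluating the functions $p_0,\dots,p_{N-1}$ and $1/(z_r-\cdot)$ at the points $x_1,\dots,x_N,w_1,\dots,w_k$. By Schur complements, the left side of (2.2) is the expectation of $\det A/\det[p_l(x_j)]$.

The joint density is $\det[p_l(x_j)]^2/N!$. Expanding the remaining factor $\det[p_l(x_j)]$ and integrating row by row replaces the $j$th row of $A$ by its integral against $p_{j-1}\,d\mu$. The upper left block becomes the identity, so the expectation is
$$\det\Bigl[\frac1{z_r-w_s}-\int\frac{K(w_s,x)}{z_r-x}\,\mu(dx)\Bigr].$$
Finally, $\int K(w,x)\,d\mu=1$ gives $(z-w)\int K(w,x)(z-x)^{-1}d\mu=1-[\Psi(w),\Phi(z)]$. The case $k=1$ identifies $M$, and (2.2) follows. $\square$

## 3. Harmonic maps arising from unitary ensembles

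For an elementary ensemble and $z\in\mathbf C_+$, we use the principal logarithm to define
$$\Lambda(z)=\int\log(z-x)\,\rho(dx),\qquad v=e^{-\Lambda}\Psi,\qquad u=e^{\Lambda}\Phi.$$
Since $\omega_z((x,\infty))=1-\arg(z-x)/\pi$, we have $e^{-2\pi ih(z)}=D(z)/D(\bar z)$. Hence
$$Z(z)=e^{-2i\operatorname{Im}\Lambda(z)}M(\bar z,z)=[v(z),\overline{u(z)}].\tag{3.1}$$
Let $q(z)=(1+|z|^2)/\eta$.

**Proposition 3.1.** *For an elementary ensemble the following hold.*

*(i) $|Z|<1$ on $\mathbf C_+$, and $Z(z)\to e^{2\pi iH(s)}$ as $z\to s$, for each real $s$ outside the support of $\mu$.*

*(ii) $Z$ satisfies*
$$(1-|Z|^2)\,\partial\bar\partial Z+\bar Z\,\partial Z\,\bar\partial Z=0.\tag{3.2}$$

*(iii) $|v(z)|\le q(z)|v(i)|$ and $|[v(z),\overline{v(z)}]|\ge|v(i)|^2/q(z)$.*

**Proof.** (i) Moving one point to an unoccupied atom of $\mu$ changes the unimodular quantity $D(z)/D(\bar z)$. This quantity is therefore not almost surely constant, and $|Z|<1$. As $z\to s$, $h(z)$ tends to the integer $\#\{j:x_j<s\}$, and $\mathbf Eh(z)\to H(s)$.

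(ii) By Proposition 2.3, $[\Psi,\Phi]=M(z,z)=1$ and $[\Psi',\Phi]=\mathbf E(D'/D)=\Lambda'$. Hence $[v,u]=1$ and $[v',u]=0$, and differentiating the first relation gives $[v,u']=0$. So there are holomorphic functions $\alpha$ and $\beta$ such that
$$v'=\alpha u,\qquad u'=\beta v.\tag{3.3}$$
We have $[u,\bar v]=-\bar Z$. The Plücker identity $[v,u][\bar v,\bar u]=[v,\bar v][u,\bar u]-[v,\bar u][u,\bar v]$ therefore becomes
$$[v,\bar v][u,\bar u]=1-|Z|^2.\tag{3.4}$$
From (3.1) and (3.3),
$$\partial Z=\alpha[u,\bar u],\qquad\bar\partial Z=\bar\beta[v,\bar v],\qquad\partial\bar\partial Z=-\alpha\bar\beta\,\bar Z.$$
Together with (3.4), these give (3.2).

(iii) Let $U=[v,\bar v]/(2i)=|v_2|^2\operatorname{Im}m>0$. Since $m'=[v',v]/v_2^2=-\alpha/v_2^2$, the Schwarz–Pick inequality $|m'|\le\operatorname{Im}m/\eta$ gives $|\alpha|\le U/\eta$. Also $\partial U=-\alpha\bar Z/(2i)$, so $|\nabla\log U|\le1/\eta$.

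Now $q(z)=2\cosh\delta$, where $\delta$ is the hyperbolic distance from $i$ to $z$. Hence $1/q\le U(z)/U(i)\le q$. Since $m(i)=i$, Schwarz–Pick also gives $q(m(z))\le q(z)$. The bounds follow from $|v|^2=U\,q(m)$ and $|v(i)|^2=2U(i)$. $\square$

Equation (3.2) says that $Z$ is a harmonic map into the unit disc with the metric
$$\frac{|dZ|^2}{1-|Z|^2}=dr^2+\tan^2r\,d\phi^2\qquad(Z=e^{i\phi}\sin r,\ 0\le r<\pi/2).\tag{3.5}$$
This is the target metric of the complex sine-Gordon model [20]. It is incomplete, and its curvature is $-2/\cos^2r$. Let $d$ be the corresponding distance, so that $|Z_1-Z_2|\le d(Z_1,Z_2)\le\pi$.

**Lemma 3.2.** *(i) If $Z_1$ and $Z_2$ are smooth solutions of (3.2) with values in the open disc, then $d(Z_1,Z_2)$ is subharmonic.*

*(ii) If points $Z_1$ and $Z_2$ of the open disc tend to $e^{2\pi it_1}$ and $e^{2\pi it_2}$, then $\limsup d(Z_1,Z_2)\le2\pi b(t_1-t_2)$.*

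**Proof.** (i) The assertion is local, so we may suppose that both maps take values in a ball $\{r<r_0\}$ with $r_0<\pi/2$. Replace $\tan r$ by a smooth, convex, increasing function on $[0,\infty)$ that agrees with it on $[0,r_0]$. This gives a complete, simply connected surface of nonpositive curvature.

In both metrics, radial projection onto the closed ball does not increase lengths. Hence the two distances agree on the ball. The distance between two harmonic maps into a complete, simply connected manifold of nonpositive curvature is subharmonic [21], which proves (i).

(ii) Two points with $r\ge\pi/2-\varepsilon$, whose arguments differ by $\Delta$, are at distance at most $2\varepsilon+\Delta\cot\varepsilon$. So points that tend to the same boundary point have mutual distance tending to zero.

Rotations are isometries, so it remains to join $1$ to $e^{2\pi i\theta}$, for $0<\theta<1$, by a curve of length $2\pi b(\theta)$. Take the hypocycloid
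$$\Gamma(t)=(1-\theta)e^{2\pi i\theta t}+\theta e^{-2\pi i(1-\theta)t}\qquad(0<t<1).$$
It has $|\Gamma'|=4\pi\theta(1-\theta)\sin\pi t$ and $1-|\Gamma|^2=4\theta(1-\theta)\sin^2\pi t$. Its speed in the metric (3.5) is therefore $2\pi b(\theta)$. $\square$

**Proof of Theorem 1.3.** First let both ensembles be elementary. The function $e^{2\pi ic}Z_2$ also satisfies (3.2), so $d(Z_1,e^{2\pi ic}Z_2)$ is bounded and subharmonic on $\mathbf C_+$. By Proposition 3.1(i) and Lemma 3.2(ii), its upper limit at $s$ is at most $2\pi b(H_1(s)-H_2(s)-c)$, for all but finitely many real $s$. The maximum principle for bounded subharmonic functions gives (1.5).

In general, apply Lemma 2.1(i). Along the approximation, $Z$ converges pointwise and $H$ converges almost everywhere. Since $b$ is bounded and continuous, (1.5) passes to the limit. $\square$

**Remarks.** (i) Taking $k=2$ and $w_r\to z_r$ in (2.2) shows that the variance of $\sum_j1/(z-x_j)$ is $(1-|Z(z)|^2)/(4\eta^2)$. So (1.5) compares these variances explicitly.

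(ii) The formulas for $\partial U$ and $\partial Z$ give
$$\partial\log\bigl(\eta K(z,\bar z)e^{-2\operatorname{Re}\Lambda(z)}\bigr)=-\frac{\bar Z\,\partial Z}{1-|Z|^2}.$$
Thus one recovers the kernel from $\rho$, up to a constant factor, by solving the Dirichlet problem for (3.2) with boundary values $e^{2\pi iH}$ and then integrating once.

## 4. Limits of random point fields

In this section $\mathbf P_n$ is a sequence of elementary ensembles whose intensities $\rho_n$ converge vaguely to a Radon measure $\rho$. A subscript $n$ marks the objects attached to $\mathbf P_n$. We first remove the field of the distant points, as in Weierstrass's product theorem.

**Lemma 4.1.** *There are real polynomials $G_n$ such that the functions*
$$\lambda_n(z)=\int\log|z-x|\,\rho_n(dx)-\operatorname{Re}G_n(z)$$
*are uniformly bounded above on bounded sets, and converge locally uniformly on $\mathbf C\setminus\mathbf R$. For real $p$, their limit $\lambda$ satisfies*
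$$\lambda(p+i\eta)=\bigl(\rho(\{p\})+o(1)\bigr)\log\eta\qquad(\eta\to0+).\tag{4.1}$$

**Proof.** Take a continuous partition of unity $(e_k)_{k\ge0}$, with $e_k$ supported in $k-1\le|x|\le k+1$. For $k\ge3$, the functions
$$\int e_k(x)\bigl(\log|x|+\log(1-z/x)\bigr)\,\rho_n(dx)$$
are holomorphic in $|z|<k-1$ and real on the real axis. They converge as $n\to\infty$, and they are uniformly bounded on $|z|\le k-3/2$. Hence their Taylor polynomials $G_{n,k}$, of some degree independent of $n$, approximate them to within $2^{-k}$ on $|z|\le k-2$.

Let $G_n=\sum_{k\ge3}G_{n,k}$, which is a finite sum for each $n$. On a bounded set, the contributions to $\lambda_n$ from large $k$ are dominated by $2^{-k}$. The finitely many others converge off the axis and are bounded above. Near $p$, the limit is the sum of a harmonic function and the logarithmic potential of a compactly supported part of $\rho$. Dominated convergence gives (4.1). $\square$

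Choose $a_n>0$ so that $V_n=a_ne^{-G_n}\Psi_n$ has $|V_n(i)|=1$. Let $W_n=a_n^{-1}e^{G_n}\Phi_n$, and
$$F_n(z,w)=[V_n(w),W_n(z)]=e^{G_n(z)-G_n(w)}M_n(z,w).\tag{4.2}$$
On $\mathbf C_+$ let $\kappa_n=\operatorname{Im}(\Lambda_n-G_n)$. This is a harmonic conjugate of $\lambda_n$, so $\kappa_n(z)-\kappa_n(i)$ converges. By (3.1),
$$F_n(\bar z,z)=e^{2i\kappa_n(z)}Z_n(z).\tag{4.3}$$

**Lemma 4.2.** *The $V_n$ are locally uniformly bounded on $\mathbf C$, and the $W_n$ are locally uniformly bounded on $\mathbf C\setminus\mathbf R$. Moreover*
$$|[V_n(z),V_n(\bar z)]|\ge e^{2\lambda_n(z)-2\lambda_n(i)}/q(z)\qquad(z\in\mathbf C_+).\tag{4.4}$$

**Proof.** We have $|V_n|=a_ne^{\lambda_n}|v_n|$. So Proposition 3.1(iii) gives (4.4), and also $|V_n(z)|\le q(z)e^{\lambda_n(z)-\lambda_n(i)}$. By symmetry, $|V_n(z)|\le C/|\eta|$ on any bounded set, with $C$ independent of $n$. The function $\log|V_n|$ is subharmonic and $\log(1/|\eta|)$ is locally integrable. The sub-mean value inequality over discs therefore bounds $V_n$ across the real axis.

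Next, $[V_n(z),W_n(z)]=1$ and $|[V_n(\bar z),W_n(z)]|=|M_n(z,\bar z)|\le1$. Solving these two linear relations for $W_n(z)$ gives
$$|W_n(z)|\le\frac{2|V_n(z)|}{|[V_n(z),V_n(\bar z)]|},$$
which is locally bounded by (4.4). $\square$

**Proposition 4.3.** *The sequence $F_n$ converges locally uniformly on $(\mathbf C\setminus\mathbf R)\times\mathbf C$.*

**Proof.** The $F_n$ form a normal family by Lemma 4.2. Let $F$ and $\tilde F$ be limits along subsequences $(n_j)$ and $(\tilde n_j)$. Fix $s_0$ that is not an atom of $\rho$, and let $c_j=H_{n_j}(s_0)-H_{\tilde n_j}(s_0)$. Vague convergence gives
$$H_{n_j}(s)-H_{\tilde n_j}(s)-c_j\to0$$
whenever $s$ is not an atom of $\rho$. By Theorem 1.3 and dominated convergence, $Z_{n_j}-e^{2\pi ic_j}Z_{\tilde n_j}\to0$ on $\mathbf C_+$.

By (4.3), after passing to a further subsequence, we obtain a unimodular constant $\gamma$ such that $F(\bar z,z)=\gamma\tilde F(\bar z,z)$ for all $z\in\mathbf C_+$. Both functions are holomorphic in two variables. Hence $F(z,w)=\gamma\tilde F(z,w)$ for all $z$ in the lower half-plane and all $w\in\mathbf C$. Taking $w=z$, where both functions equal $1$, gives $\gamma=1$. Complex conjugation gives equality for $z\in\mathbf C_+$ as well. $\square$

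**Proposition 4.4.** *The sequence $\mathbf P_n$ converges in distribution.*

**Proof.** The intensities are locally uniformly bounded, so the sequence is tight. It suffices to show that $\mathbf E_n\exp\bigl(iX(\varphi)-i\rho_n(\varphi)\bigr)$ converges for each real $\varphi\in C_c^\infty(\mathbf R)$.

First consider, in place of $\varphi$, a function
$$\psi(x)=2\sum_{j=1}^k\bigl(\arg(\sigma_j-x)-\arg(\tau_j-x)\bigr),\tag{4.5}$$
where $\sigma_1,\dots,\sigma_k,\tau_1,\dots,\tau_k$ are distinct points of $\mathbf C_+$. Then
$$e^{iX(\psi)}=\prod_j\frac{D(\sigma_j)D(\bar\tau_j)}{D(\tau_j)D(\bar\sigma_j)}.$$
Let $(w_s)$ list the points $\sigma_j,\bar\tau_j$, and let $(z_r)$ list the points $\tau_j,\bar\sigma_j$. By (2.2) and (4.2),
$$\mathbf E_ne^{iX(\psi)-i\rho_n(\psi)}=\exp\Bigl(-2i\sum_j\bigl(\kappa_n(\sigma_j)-\kappa_n(\tau_j)\bigr)\Bigr)\,\frac{\det[F_n(z_r,w_s)/(z_r-w_s)]}{\det[1/(z_r-w_s)]}.$$
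The denominator is a nonzero Cauchy determinant. The right side converges by Proposition 4.3.

The functions (4.5) are smooth on the circle $\mathbf R\cup\{\infty\}$. Their closure in $C^1$ of this circle is an additive group, since coincident points can be perturbed. For $\sigma\in\mathbf C_+$ and $\zeta\in\mathbf C$, the closure contains
$$\lim_{k\to\infty}2k\bigl(\arg(\sigma+\zeta/k-x)-\arg(\sigma-x)\bigr)=2\operatorname{Im}\frac{\zeta}{\sigma-x}.$$
It therefore contains the closed real span of these functions. Differentiating in $\sigma$ at $i$ shows that it contains $\operatorname{Im}\bigl(\zeta(i-x)^{-l}\bigr)$ for all $l\ge1$. Together with the constants, these span the real trigonometric polynomials on the circle, which are dense in $C^1$.

So we can choose $\psi$ as in (4.5) with $\|\varphi-\psi\|_L$ arbitrarily small. By Lemma 2.2,
$$\bigl|\mathbf E_ne^{iX(\varphi)-i\rho_n(\varphi)}-\mathbf E_ne^{iX(\psi)-i\rho_n(\psi)}\bigr|\le\|\varphi-\psi\|_L$$
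for all $n$, and the result follows. $\square$

**Proof of Theorem 1.2(i) and (ii).** Given $\rho$, Lemma 2.1(ii) provides a sequence as above, and we define $\mathbf P_\rho$ to be its limit. Interlacing two such sequences shows that the limit depends only on $\rho$. Vague convergence and convergence in distribution are both metrizable. So Lemma 2.1(i) extends the conclusion from elementary ensembles to all unitary ensembles, which proves (i).

Now suppose that some sequence of unitary ensembles converges in distribution. For $\varphi\in C_c^\infty(\mathbf R)$, the variables $X(\varphi)$ are tight and have bounded variances. They are therefore bounded in $L^2$, and their means converge to the mean of the limit. Thus the intensities converge vaguely to the intensity $\rho$ of the limit field, and by (i) that field is $\mathbf P_\rho$. In particular $\mathbf P_\rho$ has intensity $\rho$, and $\rho\mapsto\mathbf P_\rho$ is a bijection onto the closure of the unitary ensembles.

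Finally, given Radon measures $\rho^{(n)}$, choose ensembles whose intensities are within $1/n$ of $\rho^{(n)}$ and whose laws are within $1/n$ of $\mathbf P_{\rho^{(n)}}$. Applying what we have proved to these ensembles shows that $\rho^{(n)}\to\rho$ if and only if $\mathbf P_{\rho^{(n)}}\to\mathbf P_\rho$. $\square$

## 5. Kernels arising from Hamiltonian systems

We keep the notation of section 4, and pass to a subsequence along which $V_n\to V$ locally uniformly. The components $f$ and $g$ of $V$ are real entire functions. The kernels
$$\hat K_n(z,w)=\frac{[V_n(z),V_n(w)]}{z-w}=a_n^2e^{-G_n(z)-G_n(w)}K_n(z,w)$$
converge locally uniformly on $\mathbf C^2$ to $K(z,w)=[V(z),V(w)]/(z-w)$, which has the form (1.1).

**Proposition 5.1.** *Suppose that $\rho(\{p\})<1$ for all $p$.*

*(i) Then $K(x,x)>0$ for all real $x$, and $\mathbf P_\rho$ is determinantal with kernel $K$ relative to $\mu=\rho/K(x,x)$.*

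*(ii) On $L^2(\mu)$ we have $0\le K\le I$, and $K-K^2$ has rank at most one.*

**Proof.** (i) The kernel $K(z,\bar w)$ is positive semidefinite. If $K(p,p)=0$, then $K(p,w)=0$ for all $w$. By symmetry $K(z,w)$ is then divisible by $(z-p)(w-p)$, so $K(p+i\eta,p-i\eta)=O(\eta^2)$. On the other hand, (4.4) and (4.1) give
$$K(p+i\eta,p-i\eta)\ge\eta^{2\rho(\{p\})+o(1)}.$$
This is a contradiction, since $\rho(\{p\})<1$.

The ensemble $\mathbf P_n$ has kernel $\hat K_n$ relative to $\hat\mu_n=\rho_n/\hat K_n(x,x)$. By positivity of the limiting diagonal, $\hat\mu_n\to\mu$ vaguely. Hence the correlation measures converge vaguely to $\det[K(x_j,x_k)]\,d\mu^{\otimes l}$. All moments of the counts in bounded intervals are bounded in $n$, so these are the correlation measures of $\mathbf P_\rho$.

(ii) We have the reproducing identity
$$\hat K_n(z,w)=\int\hat K_n(z,x)\hat K_n(w,x)\,\hat\mu_n(dx).\tag{5.1}$$
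Recall that $V_n(i)$ is a unit vector parallel to $(i,1)$. Taking $z=i$ and $w=-i$ in (5.1) shows that the positive matrix measure
$$Q_n(dx)=V_n(x)V_n(x)^T\frac{\hat\mu_n(dx)}{1+x^2}$$
has total trace one. Along a subsequence, $Q_n$ converges weakly on $\mathbf R\cup\{\infty\}$. The limit equals $VV^T\mu/(1+x^2)$ on $\mathbf R$, and has some mass $Q_\infty\ge0$ at infinity. So (5.1) gives
$$K(z,w)=\int K(z,x)K(w,x)\,\mu(dx)+\langle Q_\infty JV(z),JV(w)\rangle,\tag{5.2}$$
first for non-real $z,w$ and then, by dominated convergence, for all $z,w$.

If $Q_\infty$ were invertible, then (5.2) would give $K(z,\bar z)\ge\varepsilon|V(z)|^2$ for some $\varepsilon>0$. But $0<K(z,\bar z)\le|V(z)|^2/(2\eta)$ on $\mathbf C_+$, which is incompatible with this for large $\eta$. Hence $Q_\infty$ has rank at most one.

For compactly supported $\xi\in L^2(\mu)$, (5.2) gives $\|K\xi\|^2\le\langle K\xi,\xi\rangle_{L^2(\mu)}\le\|K\xi\|\,\|\xi\|$. Thus $0\le K\le I$, and the last term of (5.2) is the kernel of $K-K^2$. $\square$

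We state without proof the inverse theorem of de Branges [7, Theorem 40], in the form that we need.

**Lemma 5.2.** *Let $V=(f,g)$ be a real entire vector without zeros, such that $f/g$ maps $\mathbf C_+$ into itself. Then there are an interval $(t_0,t_1]$, a locally integrable real symmetric matrix function $E(t)\ge0$, and solutions of $J\Psi_z'(t)=zE(t)\Psi_z(t)$, such that $\Psi_z(t_1)=V(z)$ and*
$$\frac{[V(z),V(w)]}{z-w}=\int_{t_0}^{t_1}\langle E(t)\Psi_z(t),\Psi_w(t)\rangle\,dt.$$

**Proof of Theorem 1.2(iii).** Suppose first that all atoms of $\rho$ have mass less than one. Then $V$ has no real zeros by Proposition 5.1(i). By (4.4), it has no other zeros, and $f/g$ maps $\mathbf C_+$ into itself. So Proposition 5.1 and Lemma 5.2 give the assertions about the kernel.

For general $\rho$, it remains to show that adding a fixed point at $p$ turns $\mathbf P_\rho$ into $\mathbf P_{\rho+\delta_p}$. Let $(\mu_n,N_n)$ be elementary ensembles converging to $\mathbf P_\rho$, and choose $y_n\to p$ outside the support of $\mu_n$. As $T\to\infty$, the ensemble
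$$\bigl((x-y_n)^{-2}\mu_n+T\delta_{y_n},\ N_n+1\bigr)$$
converges to $(\mu_n,N_n)$ with a fixed point added at $y_n$. Hence $\mathbf P_\rho$ with a point added at $p$ lies in the closure of the unitary ensembles. Its intensity is $\rho+\delta_p$, so part (ii) identifies it. By continuity, the same holds for any locally finite family of fixed points. $\square$

## 6. Determinantal random point fields with a given diagonal

We now show that every projection of the form (1.1) is an increasing limit of kernels of unitary ensembles. The construction uses rank one unitary perturbations in the manner of Clark [12]. For the related analytic structure of such projections, see Bufetov and Romanov [10].

**Proof of Theorem 1.2(iv).** Let $\mathcal H$ be the range of $K$. If $\rho(\{p\})=1$, then the indicator of $\{p\}$ belongs to $\mathcal H$ and splits off as a fixed point. By part (iii) we may remove these points, so we assume that $\mathcal H$ contains no nonzero function supported at a single point.

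Let $S$ be the unitary operator of multiplication by $s(x)=(x+i)/(x-i)$. The commutator $SK-KS$ has kernel
$$-2i\,\frac{f(x)g(y)-f(y)g(x)}{(x-i)(y-i)},$$
so its rank is at most two. This rank is the sum of the ranks of $(I-K)SK$ and $KS(I-K)$, which are transposes of each other. Hence both have the same rank $r\le1$. The spaces $\mathcal D=\{\xi\in\mathcal H:S\xi\in\mathcal H\}$ and $S\mathcal D$ both have codimension $r$ in $\mathcal H$.

The operator $(S-I)K$ is compact, because $K$ is locally of trace class and $s-1$ vanishes at infinity. If $r=0$, then $\mathcal H$ is spanned by eigenvectors of $S$. These are supported at single points, so $\mathcal H=0$ and the field is $\mathbf P_0$.

Suppose that $r=1$. Choose unit vectors $e\in\mathcal H\ominus\mathcal D$ and $e'\in\mathcal H\ominus S\mathcal D$. For $|\theta|=1$, let $S_\theta$ be the unitary operator on $\mathcal H$ that equals $S$ on $\mathcal D$ and maps $e$ to $\theta e'$. Then $S_\theta-I$ is compact, so $\mathcal H$ has an orthonormal basis of eigenvectors of $S_\theta$. If $S_\theta\xi=\tau\xi$, then
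$$(s(x)-\tau)\,\xi(x)=(\xi\mid e)\,\zeta(x),\qquad\zeta=Se-\theta e',\tag{6.1}$$
where $(\cdot\mid\cdot)$ is the inner product of $L^2(\mu)$. Our assumption on $\mathcal H$ forces $(\xi\mid e)\ne0$ for every eigenvector, so the eigenvalues are simple.

If also $S_{\theta'}\xi'=\tau\xi'$, then $(\xi\mid\xi')=(S_\theta\xi\mid S_{\theta'}\xi')$. This gives
$$(\theta\bar\theta'-1)\,(\xi\mid e)\,\overline{(\xi'\mid e)}=0,$$
and hence $\theta=\theta'$. Since $\mu$ has only countably many atoms, we can therefore fix $\theta$ so that no eigenvalue $\tau_j$ of $S_\theta$ equals $s(p)$ for an atom $p$.

By (6.1), the eigenvectors are nonzero multiples of $\zeta/(s-\tau_j)$. By partial fractions, the first $N$ of them span the space
$$\{w_NP:\ P\text{ a polynomial},\ \deg P<N\},\qquad w_N(x)=\frac{\zeta(x)}{(x-i)^{N-1}\prod_{j\le N}(s(x)-\tau_j)}.$$
The projection $K_N$ onto this space thus defines the unitary ensemble $(|w_N|^2\mu,N)$. If $\mathcal H$ is finite dimensional, then $K$ is one of the $K_N$. Otherwise $K_N$ increases to $K$, and so converges in trace norm on bounded intervals. By Lemma 1.1, the field of $K$ lies in the closure of the unitary ensembles. By part (ii), it is $\mathbf P_\rho$. $\square$

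**Corollary 6.1.** *Let $K$ be a projection as in Theorem 1.2(iv), with intensity $\rho$.*

*(i) A sequence of unitary ensembles converges in distribution to the field of $K$ if and only if its intensities converge vaguely to $\rho$.*

*(ii) Any other such projection with intensity $\rho$ defines the same field.*

**Proof.** Combine parts (i), (ii) and (iv) of Theorem 1.2. $\square$

**Examples 6.2.** (i) The sine, Airy and Bessel kernels are projections of the form (1.1). So bulk, soft edge and hard edge universality each follow from vague convergence of the rescaled one-point measure. For example, the limit is the Airy field precisely when
$$\rho_n\to\bigl(\operatorname{Ai}'(x)^2-x\operatorname{Ai}(x)^2\bigr)\,dx.$$

(ii) For $0<\theta<1$, the discrete sine kernel $\sin\pi\theta(x-y)/(\pi(x-y))$ is a projection on $\ell^2(\mathbf Z)$. So unitary ensembles on $\mathbf Z$ converge to the discrete sine field as soon as each site is occupied with probability tending to $\theta$.

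(iii) For $0<\theta<1$, the thinned sine kernel $\theta\sin(\pi(x-y)/\theta)/(\pi(x-y))$ has the form (1.1) and satisfies $0\le K\le I$. Its intensity is Lebesgue measure, but its field is not the sine field. Hence it is not a limit of unitary ensembles, and the projection hypothesis in Theorem 1.2(iv) cannot be dropped. Likewise, no nonzero homogeneous Poisson field is such a limit.

Bufetov [9] proved that, under a growth condition, the fields of projections (1.1) have conditional laws that are unitary ensembles. We obtain a converse which needs no condition on the weights.

**Corollary 6.3.** *Let $\mathbf P$ be a random point field. For $R=1,2,\dots$, let $\mathcal F_R$ be generated by the configuration outside $[-R,R]$ and the number of points inside. Suppose that, for each $R$, the conditional law of the points in $[-R,R]$ given $\mathcal F_R$ is almost surely a unitary ensemble or the empty field. Then $\mathbf P$ is a mixture of the fields $\mathbf P_\rho$. If $\bigcap_R\mathcal F_R$ is trivial, then $\mathbf P$ is a single $\mathbf P_\rho$.*

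**Proof.** The $\sigma$-algebras $\mathcal F_R$ decrease. Apply the reverse martingale theorem to a countable convergence determining family of bounded local functionals. Almost surely, the conditional ensembles converge in distribution to $\mathbf P(\,\cdot\mid\bigcap_R\mathcal F_R)$. By Theorem 1.2(ii), this limit is some $\mathbf P_\rho$. Averaging gives the result. $\square$
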